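# Linear-Exponential Inequalities in Many Bases: Decidability by Elimination of Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the existential theory of the real field with predicates for the powers of 2 and the powers of 3 is decidable. We also prove decidability of existential Presburger arithmetic with any number of power predicates, provided that the bases lie in a multiplicative group of rank two or form a *generic* set. Almost all sets of primes of a given size are generic, and under Schanuel's conjecture all of them are. Earlier procedures handle one predicate over the reals and two over the integers.

Our procedure eliminates exponents one at a time. It rests on a lower bound, of the kind given by the Subspace Theorem, for sums of arbitrarily many exponentials. We show that the constants in this bound are computable from the number of terms. The procedure depends on two integers, fixed by the bases, which we prove to exist but do not determine.

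## 1 Introduction

Integer linear-exponential programming adds exponential terms $2^x$ to integer linear programming. Chistikov, Mansutti and Starchak [5] proved that its feasibility problem is in NP for any single base, and ended their paper by asking what can be decided with several bases. The new difficulty is cancellation. Distinct powers of 2 differ by a factor of at least 2, whereas powers of different bases can agree in many leading digits.

We fix a finite set $B$ of integer bases $b\ge2$ and study *stratified systems*. These have *exponent variables* $x_i$ over $\mathbb N$ and *value variables* $y_j$ over $\mathbb Z$. They are conjunctions of constraints of the two forms

$$\sum_i a_i x_i+d\le0\qquad\text{and}\qquad \sum_j a_j y_j+\sum_i\sum_{b\in B}c_{i,b}\,b^{x_i}+d\le 0,$$

with integer coefficients. Thus exponents may be compared with one another, but not with values. A stratified system is *separated* if each exponent variable is used with one base only, and each constraint of the first form involves variables of one base only.

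The *rank* of $B$ is the rank of the multiplicative group it generates. For example, $\{2,3,6,12,18\}$ has rank two. We call $B$ *generic* if it is multiplicatively independent and the numbers $1/\log b$, for $b\in B$, are linearly independent over $\mathbb Q$.

**Theorem 1.** *If $B$ has rank at most two, then feasibility of stratified systems over $B$ is decidable. If $B$ is generic, then feasibility of separated systems over $B$ is decidable.*

As an example, the constraints

$$-2^w\le 2^x+3^y-6^z\le2^w,\qquad 2w\le x$$

ask for three exponentials whose signed sum loses half of its digits. Baker's theory of linear forms in logarithms controls cancellation between two terms. A procedure for Theorem 1 must handle any number of terms.

Our main application is to logic. Write $b^{\mathbb N}$ and $b^{\mathbb Z}$ for the sets of powers of $b$ with natural and with integer exponents.

**Theorem 2.** *Let $B$ have rank at most two or be generic. Then the existential theories of*

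$$(\mathbb Z,0,1,+,\le,(b^{\mathbb N})_{b\in B})\qquad\text{and}\qquad(\mathbb R,0,1,+,\cdot,\le,(b^{\mathbb Z})_{b\in B})$$

*are decidable.*

To our knowledge, the first statement was known only for two bases [16] and the second only for one [7]. Both full first-order theories are undecidable for two independent bases [13, 15].

Genericity is a mild condition.

**Proposition 3.** *If a set of $k$ primes is generic, then it stays generic when one more prime is added, with at most $(k-1)^2$ exceptions for the added prime. Under Schanuel's conjecture, every multiplicatively independent set of bases is generic.*

So Theorem 2 holds for $\{2,3,p\}$ for every prime $p\ge5$, with at most one exception. For each $k$, it holds for a proportion tending to 1 of the $k$-element subsets of the first $n$ primes, as $n\to\infty$.

The proofs rest on the following bound. Here $\log$ is the binary logarithm, and $h(a/b)=\log\max(a,b)$ for coprime positive integers $a,b$.

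**Theorem 4.** *Let $\Gamma$ be the group generated by a finite non-empty set of primes. There is a computable function $\Psi$, with $\Psi(N)\ge N$, that has the following property. Let $N\ge t\ge1$ and $X\ge\Psi(N)$ be integers. Let $c_1,\dots,c_t$ be non-zero integers and $\gamma_1,\dots,\gamma_t\in\Gamma$, with*

$$\log|c_i|\le X/\Psi(N),\qquad h(\gamma_i)\le NX,\qquad h(\gamma_i/\gamma_j)\ge X/N\quad(i\ne j).$$

*Then $|c_1\gamma_1+\dots+c_t\gamma_t|>2^{-X/N}\max_i\gamma_i$.*

Without the word "computable", this is a consequence of the Subspace Theorem [8, 18].

**Limits of the results.** The function $\Psi$ is given by a program containing two integer constants, which depend only on $\Gamma$. We do not know their values. We therefore prove that decision procedures exist without exhibiting them, and we obtain no complexity bound. We also cannot show that any particular triple of primes, such as $\{2,3,5\}$, is generic.

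**A look ahead.** Section 2 reviews earlier work and Section 3 fixes notation. Section 4 proves Theorem 4 from two lemmas, whose proofs are in Appendix A. Section 5 presents the elimination procedure and Section 6 proves it correct. Section 7 derives Theorems 1 and 2. Proposition 3 is proved in Appendix B.

## 2 Arithmetic theories with several sets of powers

*Presburger arithmetic with two power predicates* is undecidable for independent bases, by a theorem of Hieronymi and Schulz [15]. Karimov, Luca, Nieuwveld, Ouaknine and Worrell [16] decided its existential fragment, and Nieuwveld [17] extended this to Büchi predicates in two coprime bases. Both use Baker's theorem to control cancellation and Kronecker's theorem to construct large solutions. We use Kronecker's theorem in the same way, in higher dimension. The paper [16] also explains why we restrict to stratified systems: a procedure for unrestricted exponentiation in bases $\alpha,\beta$ would decide which blocks of digits occur in $\log_\beta\alpha$.

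*With three or more predicates*, Hieronymi, Reitmeir and Wang [14] axiomatise the universal theory, but show their axioms to be computable only for two bases. Dong and Shafrir [6] meet the same boundary for equations. The hypothesis on the numbers $1/\log b$ is anticipated in [14] and is used in [2] for monadic theories.

*The real field with the predicate $2^{\mathbb Z}$* is decidable, by van den Dries [7]. Gallego-Hernández and Mansutti [12] study the complexity of its existential fragment. With $2^{\mathbb Z}$ and $3^{\mathbb Z}$ together, the integers are definable [13]. By Theorem 2 and the undecidability of Hilbert's tenth problem, they have no existential definition without parameters.

*Sums of exponentials* have effective lower bounds for two terms. Effective results beyond this need few terms and few primes [1]. The quantitative Subspace Theorem confines exceptional sums to boundedly many ranges of heights [10], but that bound grows with the number of terms. Our proof needs a bound that does not. To obtain one we use the finite rank of $\Gamma$, following the method of Vojta and Faltings [11, 20]. The idea that known exceptional solutions bound all later ones is the Thue–Siegel principle [3].

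## 3 Preliminaries

We write $\|\boldsymbol x\|$ for the maximum norm of a vector, and $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial.

**Heights and places.** Throughout, $S$ is a set of $s\ge1$ primes and $\Gamma$ is the group they generate. A *place* is an element $v$ of $S\cup\{\infty\}$. The absolute value $|\cdot|_\infty$ is the usual one, and $|\cdot|_p$ is the $p$-adic one with $|p|_p=1/p$. For a non-zero integer $c$ and for $\gamma\in\Gamma$,

$$1/|c|\le|c|_v\le|c|,\qquad \big|\log|\gamma|_v\big|\le h(\gamma)=\sum_w\max(0,\log|\gamma|_w),$$

where the sum is over all places. Also $h(\gamma\gamma')\le h(\gamma)+h(\gamma')$ and $h(\gamma^n)=|n|\,h(\gamma)$.

**Generators.** We work with multiplicatively independent rationals $g_1,\dots,g_k>1$ in $\Gamma$ and variables $x_1,\dots,x_n$, in one of two settings.

- **(R)** We have $k=2$. Every integer $2\times n$ matrix is *admissible*.
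- **(G)** The $g_j$ form a generic set of bases, and each variable has a sort in $\{1,\dots,k\}$. An integer $k\times n$ matrix is *admissible* if its $j$th row is supported on the variables of sort $j$, for all $j$.

For an admissible $A$ and $\boldsymbol x\in\mathbb R^n$, put

$$\lambda_A(\boldsymbol x)=\sum_j(A\boldsymbol x)_j\log g_j .$$

For integer $\boldsymbol x$, the number $2^{\lambda_A(\boldsymbol x)}$ lies in $\Gamma$. By multiplicative independence, its height is within a computable constant factor of $\|A\boldsymbol x\|$.

**Exponential systems.** An *exponential polynomial* is a finite sum $P=\sum_Ac_A2^{\lambda_A}$, over distinct admissible matrices, with non-zero integer coefficients. An *exponential system* is a Boolean combination of conditions $P>0$ and $P=0$. Exponential polynomials form a ring. Substituting an integer for a variable and clearing denominators gives a system with one variable fewer.

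## 4 Cancellation in sums of exponentials

The plan for Theorem 4 is to show that counterexamples occupy a bounded number of widely separated scales, with a bound independent of $N$. We first generalise the notion of a counterexample, so that we can argue by induction.

**Cancellations.** Let $N,X$ be positive integers and let $F\ge1$ be rational. An *$(N,F)$-cancellation at scale $X$* is a triple $(P,\xi,v)$. Here $P=\sum_{\boldsymbol k\in K}c_{\boldsymbol k}\boldsymbol z^{\boldsymbol k}$ is a non-zero Laurent polynomial in $d\le N$ variables with non-zero integer coefficients, $\xi\in\Gamma^d$, and $v$ is a place. We require:

- **(C1)** $\|\boldsymbol k\|\le N$ for all $\boldsymbol k\in K$, and $h(\xi_i)\le NX$ for all $i$;
- **(C2)** $\log|c_{\boldsymbol k}|\le X/F$ for all $\boldsymbol k\in K$;
- **(C3)** $h(\xi^{\boldsymbol k-\boldsymbol k'})\ge X/N$ for all distinct $\boldsymbol k,\boldsymbol k'\in K$;
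- **(C4)** $|P(\xi)|_v\le2^{-X/N}\max_{\boldsymbol k\in K}|\xi^{\boldsymbol k}|_v$.

We call $d$ the *dimension*. These conditions are decidable, and they remain true if $N$ increases or $F$ decreases. If $F>N$, then (C2) and (C4) force $P$ to have at least two terms, so $d\ge1$.

**Chains.** An *$(N,F)$-chain of length $m$* is a sequence of $(N,F)$-cancellations at scales $X_1,\dots,X_m$ such that $X_j\ge FX_{j-1}$ for all $j$, where $X_0=1$. A subsequence of a chain is a chain.

**Lemma 5.** *From $N$ one can compute an integer $C\ge1$ with the following property for all $F\ge C$. Consider an $(N,F)$-chain of length $s+1$ whose members have the same place. Then for some member $(P,\xi,v)$, at scale $X$ say, there is a non-zero integer Laurent polynomial $R$ with exponents of norm at most $C$ such that*

$$R(\xi)=0\qquad\text{and}\qquad\log\|R\|\le CX/F.$$

We call such an $R$ a *relation* for this member.

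The number $s+1$ comes from a count. We seek an auxiliary polynomial that vanishes along the intersection of the $s+1$ hypersurfaces, to an order that is a fraction $1/q$ of its degree. This uses up a fraction of about $q^{-(s+1)}$ of its coefficients. We allow only monomials whose values lie in a cube of $\Gamma\cong\mathbb Z^s$ of relative side $1/L$, which keeps a fraction $L^{-s}$ of them. So $q$ can be much smaller than $L$. The value of the polynomial is then too small to be non-zero.

A relation allows us to lower the dimension.

**Lemma 6.** *From $N$ one can compute $N_1\ge N$. From $N$ and an integer $G\ge1$ one can compute integers $N_2\ge N$ and $F_0\ge C$ with the following property for all $F\ge F_0$. If an $(N,F)$-cancellation of dimension $d$ at scale $X\ge F$ has a relation, then there is an $(N_1,G)$-cancellation or an $(N_2,F/C)$-cancellation of dimension $d-1$ at scale $X$.*

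**Proposition 7.** *Let $m=s(s+1)+1$. There is a computable function $F$, with $F(N)>N$, such that no $(N,F(N))$-chain has length $m$.*

*Proof.* By recursion on $t$, we compute integers $F(N,t)>N$ such that no $(N,F(N,t))$-chain of length $m$ has total dimension at most $t$. For $t=0$, take $N+1$.

For $t\ge1$, obtain $C$ and $N_1$ from Lemmas 5 and 6. Put $G=F(N_1,t-1)$ and obtain $N_2$ and $F_0$ from Lemma 6. Define

$$F(N,t)=\max\{N+1,\;F_0,\;G,\;C\cdot F(N_2,t-1)\}.$$

Suppose that a chain as above exists. There are $s+1$ places, so $s+1$ of its members have the same place. By Lemma 5, one of them has a relation. Replace that member by the cancellation from Lemma 6. The result is an $(N_1,G)$-chain or an $(N_2,F(N_2,t-1))$-chain, of length $m$ and total dimension at most $t-1$. This is a contradiction.

Finally, put $F(N)=F(N,mN)$. ∎

*Proof of Theorem 4.* Let $\ell(N)$ be the greatest length of an $(N,F(N))$-chain, so that $0\le\ell(N)<m$. Let $\ell^*$ be the largest value that $\ell$ takes infinitely often. Let $N^*$ be such that $\ell(N)\le\ell^*$ for all $N\ge N^*$. These are the two constants in our program.

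On input $N$, search for an integer $N'\ge\max(N,N^*)$ together with an $(N',F(N'))$-chain of length $\ell^*$. Such chains are finite objects that can be checked, and they exist for infinitely many $N'$. Hence the search terminates. Let $Y$ be the last scale of the chain found, with $Y=1$ if $\ell^*=0$. Output $\Psi(N)=F(N')\,Y$.

A counterexample to the theorem would give an $(N,\Psi(N))$-cancellation $(\sum_ic_iz_i,(\gamma_i)_i,\infty)$ at a scale $X\ge F(N')\,Y$. This is also an $(N',F(N'))$-cancellation. It extends the chain to length $\ell^*+1$, contrary to $N'\ge N^*$. ∎

## 5 Solving exponential systems: an overview

Fix an exponential system $\Phi$ in $n\ge1$ variables, in setting (R) or (G). The procedure either guesses a small solution or guesses a direction in which a large solution lies. Along that direction, the ratios between competing monomials can be treated as real unknowns and eliminated. As in [5], the analysis is driven by the terms that dominate.

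**Cells.** Let $\mathcal M$ be the finite set of admissible matrices whose entries are bounded, in absolute value, by twice the largest absolute value of an entry of a matrix in $\Phi$. It contains all differences of matrices in $\Phi$. It is also closed under replacing rows by zero.

Two points of $\mathbb R^n$ lie in the same *cell* if every $\lambda_A$ with $A\in\mathcal M$ has the same sign at both. For a cell $\sigma$, we use two subspaces:

- $U$ is the linear span of $\sigma$. It is the common kernel of the forms $\lambda_A$, $A\in\mathcal M$, that vanish on $\sigma$, and $\sigma$ is open in $U$.
- $V$ is the smallest rational subspace containing $U$. A rational linear form vanishes on $U$ if and only if it vanishes on $V$.

**Weights and classes.** Let $A,A'$ be matrices of a polynomial $P$ in $\Phi$. They have the same *weight* if $\lambda_{A-A'}$ vanishes on $U$. We call $A$ *heavier* than $A'$ if $\lambda_{A-A'}$ is positive on $\sigma$. They are in the same *class* if $A-A'$ vanishes on $V$. Every weight is a union of classes.

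Write $P_\omega$ for the sum of the terms of weight $\omega$, and $P_\kappa$ for the sum of the terms of class $\kappa$. Then

$$
\begin{aligned}
P_\kappa(\boldsymbol x+\boldsymbol v)&=2^{\lambda_A(\boldsymbol v)}P_\kappa(\boldsymbol x)&&(A\in\kappa,\ \boldsymbol v\in V),\\
P_\omega(\boldsymbol x+\boldsymbol u)&=2^{\lambda_A(\boldsymbol u)}P_\omega(\boldsymbol x)&&(A\in\omega,\ \boldsymbol u\in U).
\end{aligned}\tag{1}
$$

**Solutions along a cell.** We say that $P$ is *null* at $\boldsymbol x\in\mathbb R^n$ if $P_\kappa(\boldsymbol x)=0$ for every class $\kappa$. Otherwise, its *leading weight* at $\boldsymbol x$ is the heaviest $\omega$ containing a class with $P_\kappa(\boldsymbol x)\ne0$. Its *leading value* is $P_\omega(\boldsymbol x)$.

A point $\boldsymbol x\in\mathbb R^n$ is a *$\sigma$-solution* of $\Phi$ if both of the following hold:

- every polynomial of $\Phi$ is null at $\boldsymbol x$ or has a non-zero leading value;
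- $\Phi$ becomes true when null polynomials are replaced by 0 and all others by their leading values.

For example, take $0<2^x-3^y<2^z$ and the ray $x=z=y\log3>0$. Then $V$ is the plane $x=z$, and all terms have the same weight. Moving within $V$ multiplies $3^y/2^x$ by an arbitrary $\rho>0$. So the coset $(x,y,z)+V$ contains a $\sigma$-solution exactly when $0<2^x-\rho\,3^y<2^z$ for some real $\rho>0$.

**Algorithm 1 (ExpSat).**

```
Input:    an exponential system Φ.
Ensuring: some branch returns true iff Φ has an integer solution.

1  while Φ has variables do
2      X0 ← the bound of Lemma 11
3      guess an integer vector x with ‖x‖ < X0, or a cell σ ≠ {0}
4      if a vector was guessed then return Φ(x)
5      Φ ← the system Φ_σ of Lemma 10
6      let v be an integer vector in V, and i an index, with v_i > 0
7      guess r ← integer in [0, v_i − 1]
8      Φ ← Φ with r substituted for x_i
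9  return the truth value of Φ
```

## 6 Algorithm 1: a walkthrough

### 6.1 The geometry of cells

This is the only place where the hypotheses on the bases are used, apart from multiplicative independence of the generators.

**Lemma 8.** *The cells and their spaces $U,V$ can be computed. Moreover, let $E_1,\dots,E_r$ be admissible matrices such that each $\lambda_{E_i}$ vanishes on $U$, and no non-trivial rational combination of the $E_i$ vanishes on $V$. Then the forms $\lambda_{E_i}$ are linearly independent on $V$.*

*Proof in setting (R).* The number $\theta=\log g_2/\log g_1$ is transcendental, by the Gelfond–Schneider theorem. Hence $\mathbb Q(\theta)$ is a computable ordered field, and the cells can be found by linear programming over it. The space $U$ has a basis of vectors $\sum_l\theta^l\boldsymbol u_l$ with integer $\boldsymbol u_l$. All these $\boldsymbol u_l$ together span $V$.

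Let $\boldsymbol a_i,\boldsymbol b_i$ be the rows of $E_i$, and suppose that the forms $\boldsymbol a_i+\theta\boldsymbol b_i$ are dependent on $V$. Since $V$ is rational, there is a dependence

$$\sum_ic_i(\theta)(\boldsymbol a_i+\theta\boldsymbol b_i)=0\quad\text{on }V$$

with integer polynomials $c_i$, not all zero. Let $e$ be their largest degree and let $c_i^*$ be the coefficient of $\theta^e$ in $c_i$. Put $E=\sum_ic_i^*E_i$, with rows $\boldsymbol a,\boldsymbol b$.

Evaluate the dependence at rational points of $V$ and take the coefficient of $\theta^{e+1}$. This shows that $\boldsymbol b$ vanishes on $V$. Since $\lambda_E$ vanishes on $U$, the form $\boldsymbol a$ vanishes on $U$, and hence on $V$. So $E$ vanishes on $V$, a contradiction.

*Proof in setting (G).* Let $D$ multiply the coordinates of sort $j$ by $\log g_j$, and let $\pi_j$ be the projection onto these coordinates. Then $\lambda_A(\boldsymbol x)=\boldsymbol a\cdot D\boldsymbol x$, where $\boldsymbol a$ is the sum of the rows of $A$. So $D$ maps the cells to the cells of a rational arrangement, which can be computed. In particular, $DU$ is rational.

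The space $W=\bigoplus_j\pi_j(DU)$ is rational, is invariant under $D$, and contains $U$. Suppose that a rational form $\boldsymbol c$ vanishes on $U$. For every rational $\boldsymbol t\in DU$,

$$\sum_j\frac{\boldsymbol c\cdot\pi_j\boldsymbol t}{\log g_j}=0 .$$

By genericity every numerator is zero, so $\boldsymbol c$ vanishes on $W$. Hence $V=W$.

It follows that an admissible matrix vanishes on $V$ exactly when the sum of its rows does. The row sums of the $E_i$ are therefore independent on $V$ over $\mathbb Q$, and hence over $\mathbb R$. They remain independent after composition with $D$, which is an automorphism of $V$. ∎

### 6.2 From real points to integer solutions

**Lemma 9.** *If $\sigma\ne\{0\}$ and $\Phi$ has a $\sigma$-solution in $\mathbb Z^n+V$, then $\Phi$ has an integer solution.*

*Proof.* Let $\boldsymbol x$ be such a $\sigma$-solution. Each proper rational subspace of $V$ meets $U$ in a proper subspace, and countably many of these cannot cover $\sigma$. So some $\boldsymbol u\in\sigma$ lies in no proper rational subspace of $V$.

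By Kronecker's theorem, every tail of the ray $\{t\boldsymbol u:t\ge0\}$ is dense in the torus $V/(V\cap\mathbb Z^n)$. Hence there are $t_i\to\infty$ and $\boldsymbol e_i\to0$ in $V$ such that the points $\boldsymbol x_i=\boldsymbol x+\boldsymbol e_i+t_i\boldsymbol u$ are integral.

By (1), every class sum that vanishes at $\boldsymbol x$ vanishes at $\boldsymbol x_i$. In particular, null polynomials vanish at $\boldsymbol x_i$. If $P$ has leading weight $\omega$ at $\boldsymbol x$, and $A\in\omega$, then (1) also gives

$$2^{-t_i\lambda_A(\boldsymbol u)}P(\boldsymbol x_i)\longrightarrow P_\omega(\boldsymbol x)\ne0 .$$

So $\boldsymbol x_i$ satisfies $\Phi$ for all large $i$. ∎

### 6.3 Eliminating the real directions

**Lemma 10.** *One can compute an exponential system $\Phi_\sigma$ that holds at $\boldsymbol y\in\mathbb Z^n$ exactly when $\boldsymbol y+V$ contains a $\sigma$-solution of $\Phi$.*

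*Proof.* Consider the group generated by the differences of matrices of equal weight in the polynomials of $\Phi$. Its quotient by the subgroup of matrices that vanish on $V$ is finitely generated and torsion-free. Compute matrices $E_1,\dots,E_r$ that induce a basis of this quotient.

Put $\rho_i=2^{\lambda_{E_i}(\boldsymbol v)}$. By Lemma 8, the vector $\boldsymbol\rho$ ranges over all of $\mathbb R_{>0}^r$ as $\boldsymbol v$ ranges over $V$. By (1), the value $P_\omega(\boldsymbol y+\boldsymbol v)$ is a positive multiple of

$$\sum_{\kappa\subseteq\omega}P_\kappa(\boldsymbol y)\,\boldsymbol\rho^{\boldsymbol n_\kappa}$$

for computable integer vectors $\boldsymbol n_\kappa$. Also, $P_\kappa(\boldsymbol y+\boldsymbol v)=0$ if and only if $P_\kappa(\boldsymbol y)=0$.

The required condition is thus a formula of the real field, with parameters $P_\kappa(\boldsymbol y)$ and existentially quantified variables $\boldsymbol\rho$. Tarski–Seidenberg quantifier elimination turns it into a Boolean combination of sign conditions on integer polynomials in the $P_\kappa(\boldsymbol y)$. This is an exponential system. ∎

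### 6.4 Large solutions lie along cells

**Lemma 11.** *One can compute $X_0\ge1$ such that every integer solution $\boldsymbol x$ of $\Phi$ with $\|\boldsymbol x\|\ge X_0$ is a $\sigma$-solution for some cell $\sigma\ne\{0\}$.*

*Proof.* Implied constants in this proof are computable from $\Phi$. We choose large integers $c_1\ge4$ and $c_2$ below, and the implied constants do not depend on them. Put

$$N_{n+1}=1,\qquad N_j=c_2\Psi(c_1N_{j+1})\quad(j=n,\dots,0),\qquad X_0=N_0 .$$

Let $\boldsymbol x$ be an integer solution with $X=\|\boldsymbol x\|\ge X_0$.

*Finding the cell.* Let $U_j$ be the common kernel of the forms $\lambda_A$, $A\in\mathcal M$, that satisfy $|\lambda_A(\boldsymbol x)|\le X/N_j$. Then $U_0\supseteq\dots\supseteq U_{n+1}$, so $U_j=U_{j+1}$ for some $j\le n$. Call this space $U$, and put

$$T=X/N_{j+1},\qquad N=c_1N_{j+1}.$$

Call a quantity *negligible* if it is $O(X/N_j)$. Constants are negligible, because $X\ge N_j$. We take $c_2$ so large that each negligible quantity below is at most $X/\Psi(N)$. Note that $X/\Psi(N)\le X/N\le T/4$.

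By the definition of $U_j$, we can write $\boldsymbol x=\boldsymbol u+\boldsymbol e$ with $\boldsymbol u\in U$ and $\|\boldsymbol e\|$ negligible. The constant is computable by the linear algebra of Lemma 8. In particular $\boldsymbol u\ne0$. By the definition of $U_{j+1}$, for every $A\in\mathcal M$,

$$\lambda_A\text{ vanishes on }U\qquad\text{or}\qquad|\lambda_A(\boldsymbol x)|>T.\tag{2}$$

In the second case, $\lambda_A(\boldsymbol u)$ is non-zero and has the sign of $\lambda_A(\boldsymbol x)$, since $\lambda_A(\boldsymbol e)$ is negligible. So the cell $\sigma$ containing $\boldsymbol u$ has span $U$.

*Bounding the leading value.* Let $P$ be a polynomial of $\Phi$. If $P$ is null at $\boldsymbol x$, then $P(\boldsymbol x)=0$. Otherwise, let $\omega$ be its leading weight. Let $\kappa_1,\dots,\kappa_t$ be the classes in $\omega$ whose sums are non-zero at $\boldsymbol x$, and pick $A_i\in\kappa_i$.

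For $A\in\kappa_i$ we have $(A-A_i)\boldsymbol x=(A-A_i)\boldsymbol e$. So the numbers $2^{\lambda_{A-A_i}(\boldsymbol x)}$ have negligible heights. They have a common denominator $\Pi\in\Gamma$ with $\log\Pi$ negligible. Therefore

$$P_\omega(\boldsymbol x)=\sum_{i=1}^ta_i\gamma_i,\qquad\gamma_i=2^{\lambda_{A_i}(\boldsymbol x)}/\Pi,$$

where the $a_i$ are non-zero integers with $\log|a_i|$ negligible.

For $i\ne i'$, some row of $A_i-A_{i'}$ does not vanish on $V$, and hence does not vanish on $U$. Apply (2) to the matrix that keeps only this row. We obtain $\|(A_i-A_{i'})\boldsymbol x\|=\Omega(T)$, and so $h(\gamma_i/\gamma_{i'})=\Omega(T)$. Also $t=O(1)$ and $h(\gamma_i)=O(X)$.

For large $c_1$, the hypotheses of Theorem 4 therefore hold with this $N$. It gives

$$|P_\omega(\boldsymbol x)|>2^{-T/4}\gamma_1\ge2^{\lambda_{A_1}(\boldsymbol x)-T/2}.$$

*Comparing signs.* Weights heavier than $\omega$ contribute zero to $P(\boldsymbol x)$. By (2), lighter weights contribute at most $\|P\|\,2^{\lambda_{A_1}(\boldsymbol x)-T}$ in absolute value. Since $\log\|P\|$ is negligible, this is less than $|P_\omega(\boldsymbol x)|$. So the leading value is non-zero and has the sign of $P(\boldsymbol x)$. Hence $\boldsymbol x$ is a $\sigma$-solution. ∎

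**Proposition 12.** *In settings (R) and (G), it is decidable whether an exponential system has an integer solution.*

*Proof.* By Lemmas 9–11, $\Phi$ is satisfiable exactly when it has a solution of norm less than $X_0$, or $\Phi_\sigma$ is satisfiable for some $\sigma\ne\{0\}$. The set of solutions of $\Phi_\sigma$ is invariant under translation by $V\cap\mathbb Z^n$. So lines 6–8 of Algorithm 1 preserve satisfiability in at least one branch, and they remove a variable. Every guess ranges over a computable finite set, so all branches can be explored. ∎

## 7 Proofs of Theorem 1 and Theorem 2

If $B$ has rank at most two, we use setting (R), with $g_1,g_2$ generating a group that contains $B$. If $B$ is generic, we use setting (G), with the bases as generators.

*Proof of Theorem 1.* Regard the exponentials as free integer variables, and eliminate the value variables by quantifier elimination for Presburger arithmetic, for instance with the procedure GaussQE of [5]. This leaves a Boolean combination of linear constraints and divisibility constraints on the exponentials.

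Modulo a common multiple of the divisors, the sequences $(b^x)_{x\in\mathbb N}$ are eventually periodic. Compute a threshold $r_0$ and a period $\pi$ that work for all bases. For each exponent variable $x$, guess a value below $r_0$, or guess $r\in[r_0,r_0+\pi)$ and substitute $r+\pi x'$ for $x$, with $x'\ge0$. Every divisibility constraint now evaluates to true or false.

It remains to express the linear constraints on exponents, including those of the form $x'\ge0$. Rewrite $\boldsymbol a\cdot\boldsymbol x+d\le0$ as $g^dg^{\boldsymbol a\cdot\boldsymbol x}-1\le0$. Here $g=g_1$ in setting (R), and $g$ is the base of the variables involved in setting (G). After clearing denominators we have an exponential system, and Proposition 12 applies. ∎

*Proof of Theorem 2.* Bring the sentence to negation normal form. Using a fresh exponent variable $x$ each time, replace:

- a literal saying that $\tau$ is a power of $b$ by $\tau=b^x$;
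- its negation by $\tau\le0\,\lor\,b^x<\tau<b\cdot b^x$.

The variable $x$ ranges over $\mathbb N$ for the first structure and over $\mathbb Z$ for the second.

For the first structure, the result is equivalent to a finite disjunction of separated systems, and Theorem 1 applies. For the second, eliminate the real variables by the Tarski–Seidenberg theorem, treating the $b^x$ as parameters. This gives an exponential system, and Proposition 12 applies. ∎

## 8 Future directions

The first question is whether the constants $\ell^*$ and $N^*$ can be determined. We expect that $\ell^*=0$. Knowing both constants would make Algorithm 1 explicit. Complexity bounds comparable to the NP bound of [5] would need much better estimates than those of Section 4.

Our hypotheses on the bases leave a gap. Genericity is unproved for $\{2,3,5\}$, and a set such as $\{2,3,5,6\}$ is neither generic nor of rank two. For such sets Theorem 4 still holds, and the obstacle is Lemma 8.

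Finally, the argument of Section 4 excludes cancellations at $p$-adic places as well. This suggests extending Nieuwveld's theorem on Büchi predicates [17] to three or more coprime bases.

## A Proofs from Section 4: cancellation in sums of exponentials

In this appendix, the constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are computable from $N$ and $S$ alone.

**Changes of variables.** A matrix $T\in\mathrm{GL}_d(\mathbb Z)$ replaces each exponent $\boldsymbol k$ by $T\boldsymbol k$. It replaces $\xi$ by the point $\xi'$ with $\xi'^{\,T\boldsymbol k}=\xi^{\boldsymbol k}$, so the values of all terms are preserved. The matrices we use come from a finite list computable from $N$. Hence exponents remain $O(1)$ and the heights of the coordinates remain $O(X)$. Multiplying $P$ by a monomial does not affect (C2)–(C4).

We use two published results. The first is Siegel's lemma [4, §2.9]. Consider homogeneous linear equations in $u$ unknowns, with integer coefficients bounded by $H\ge1$. If there are at most $u/2$ equations, there is a non-zero integer solution with entries bounded by $uH$.

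The second is Faltings' product theorem [11], with the explicit constants of Evertse [9]; see also [19].

**Theorem 13 (product theorem).** *Given $r\ge2$, $n\ge1$ and a rational $\eta\in(0,1]$, one can compute $C'$ with the following property. Let $Q\ne0$ be an integer polynomial in $r$ non-empty blocks of at most $n$ variables. Let its degree in block $j$ be at most $\Delta_j$, where the positive integers $\Delta_j$ satisfy $\Delta_j\ge C'\Delta_{j+1}$. Let $(\xi_1,\dots,\xi_r)$ be a rational point at which $Q$ and all its partial derivatives of orders $o_1,\dots,o_r$ in the blocks, with $\sum_jo_j/\Delta_j\le\eta$, vanish. Then for some $j$ there is a non-zero integer polynomial $R$ in block $j$ with*

$$R(\xi_j)=0,\qquad\deg R\le C',\qquad\Delta_j\log\|R\|\le C'(\Delta_1+\log\|Q\|).$$

In [9] the conclusion is that the point lies in a proper product subvariety $Z_1\times\dots\times Z_r$. The degrees of the $Z_j$ and of their field of definition are explicit constants, and their heights satisfy a bound of the displayed form. To obtain $R$, choose a $Z_j$ that is not the whole space, take an equation for it from its Chow form, and take the norm of that equation down to $\mathbb Q$.

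### A.1 Proof of Lemma 5

Let $(P_j,\xi_j,v)$ be the members of the chain, for $j=1,\dots,s+1$, with dimensions $d_j$ and scales $X_j$. We may assume that $F$ exceeds any given constant, and in particular that $F\ge2N$. Since $X_j\ge F$, we have $\log\|P_j\|=O(X_j/F)$.

**Step (i): normalisation.** For each member, change variables so that the first exponent becomes $\sum_i(2N+1)^{i-1}k_i$ and the other exponents are unchanged. Distinct terms of $P_j$ then have distinct degrees in the first variable. Call that variable $t_j$, and call the other variables $\boldsymbol w_j$.

After multiplication by a monomial, $P_j$ is a polynomial in $t_j$ of degree $e_j$, with $1\le e_j=O(1)$, whose top term is $c_jt_j^{e_j}$ for an integer $c_j$. A relation in the new variables gives a relation in the old ones.

**Step (ii): nearby roots.** Let $f_j(u)$ be the value of $P_j$ at $\xi_j$ with the first coordinate multiplied by $u$. The non-zero coefficients of $f_j$ are the values of the terms of $P_j$. By (C2) and (C4), $|f_j(1)|_v$ is at most $2^{-X_j/(2N)}$ times the largest $v$-adic absolute value of a coefficient.

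Factor $f_j=a\prod_\rho(u-\rho)$ over an algebraic closure of $\mathbb Q_v$. Every coefficient has absolute value at most $2^{e_j}|a|_v\prod_\rho\max(1,|\rho|_v)$. Hence

$$\prod_\rho\frac{|1-\rho|_v}{\max(1,|\rho|_v)}\le2^{e_j-X_j/(2N)}.$$

Some root $\rho_j$ contributes a factor of at most $2^{1-X_j/(2Ne_j)}$. For large $F$ this is at most $1/4$, which forces $|\rho_j|_v\le2$. We conclude that

$$|1-\rho_j|_v\le2^{-\Omega(X_j)}\quad\text{and}\quad|1-\rho_j|_v\le1/2.\tag{3}$$

**Step (iii): choice of monomials.** Let $L$ and $q$ be positive integers, to be chosen below. Until then, implied constants do not depend on them. Let $\Lambda$ be a sufficiently large multiple of $qX_1\cdots X_{s+1}$, and put

$$D_j=\Lambda/X_j,\qquad n_j=D_j/q .$$

Note that $\sum_jd_jD_j=O(\Lambda/F)$.

Use a separate block of variables for each member, and write $\xi=(\xi_1,\dots,\xi_{s+1})$. Consider the monomials in which every variable of block $j$ has exponent in $[0,D_j)$. There are $M=\prod_jD_j^{d_j}$ of them.

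Their values at $\xi$ have height $O(\Lambda)$, so they lie in a cube of side $O(\Lambda)$ in $\Gamma\cong\mathbb Z^s$. Cut this cube into $L^s$ equal cubes. One of these contains the values of a set $\mathcal A$ of at least $M/L^s$ monomials. There is then an integer $\Pi\in\Gamma$ with $\log\Pi=O(\Lambda/L)$ such that

$$\Pi\,\xi^{\boldsymbol a-\boldsymbol a'}\text{ is a positive integer at most }\Pi^2\qquad(\boldsymbol a,\boldsymbol a'\in\mathcal A).\tag{4}$$

**Step (iv): the auxiliary polynomial.** Consider one block, omitting the index $j$. Take integer combinations of the expressions $t^l\boldsymbol w^{\boldsymbol k}P^n$ with $0\le l<e$. To multiply such a combination by $ct$, use the identity $ct^e=P-(P-ct^e)$ whenever $t^e$ appears. This multiplies the sum of the absolute values of the coefficients by at most $\|P\|$. It changes each $\boldsymbol k$ by $O(1)$.

So $c^D$ times any of our monomials is such a combination, with $\|\boldsymbol k\|=O(D)$ and coefficient sum at most $\|P\|^D$. In block $j$, only $O(D_j^{d_j}/q)$ of these expressions have $n<2n_j$.

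Let $Q$ be a combination of the monomials in $\mathcal A$ with unknown coefficients. Expand $\big(\prod_jc_j^{D_j}\big)Q$ by multiplying the expansions in the blocks. Require the coefficient to be zero for every product in which the exponent of $P_j$ is less than $2n_j$ for all $j$. This gives at most $c_0M/q^{s+1}$ linear equations, with $c_0=O(1)$. Their coefficients are integers of absolute value at most

$$\prod_j\|P_j\|^{D_j}=2^{O(\Lambda/F)}.$$

Let $q$ be the least integer with $q^{s+1}\ge2c_0L^s$, so that $q=O(L^{s/(s+1)})$. There are then at least twice as many unknowns as equations. Since $\log M\le\Lambda/F$ for large $\Lambda$, Siegel's lemma gives a non-zero integer polynomial $Q$, supported on $\mathcal A$, with

$$\log\|Q\|=O(\Lambda/F),\qquad Q\in\big(P_1^{2n_1},\dots,P_{s+1}^{2n_{s+1}}\big).$$

Ideals are taken in the ring of Laurent polynomials over $\mathbb Q$.

**Step (v): vanishing at $\xi$.** Let $\boldsymbol i$ be a multi-index of total order at most $n_j$ in block $j$, for every $j$. Put $Q'=\boldsymbol z^{\boldsymbol i}\partial^{\boldsymbol i}Q/\boldsymbol i!$. This operator multiplies each monomial by a product of binomial coefficients. So $Q'$ is an integer polynomial supported on $\mathcal A$, with $\log\|Q'\|=O(\Lambda/F)$. By the Leibniz rule, $Q'\in(P_1^{n_1},\dots,P_{s+1}^{n_{s+1}})$.

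Let $\mu=\max_{\boldsymbol a\in\mathcal A}|\xi^{\boldsymbol a}|_v$, attained at $\boldsymbol a_0$, and suppose that $Q'(\xi)\ne0$. By (4), the number $\Pi\,Q'(\xi)/\xi^{\boldsymbol a_0}$ is a non-zero integer of absolute value at most $\|Q'\|\Pi^2$. Hence

$$|Q'(\xi)|_v\ge\frac{\mu}{\|Q'\|\,\Pi^3}\ge\mu\,2^{-O(\Lambda/L+\Lambda/F)}.\tag{5}$$

For an upper bound, let $g(u_1,\dots,u_{s+1})$ be the value of $Q'$ at $\xi$ with the first coordinate of block $j$ multiplied by $u_j$. This is a polynomial of degree less than $D_j$ in $u_j$. It lies in the ideal generated by the $f_j(u_j)^{n_j}$.

Expand $g$ around $(\rho_1,\dots,\rho_{s+1})$, whose coordinates are non-zero by (3). Every non-zero term is divisible by $(u_j-\rho_j)^{n_j}$ for some $j$. Since $|\rho_j|_v\le2$, the $v$-adic absolute values of the coefficients of this expansion sum to at most $\mu\,\|Q'\|\,3^{\sum_jD_j}$. Evaluating at $(1,\dots,1)$, and using (3) and $n_jX_j=\Lambda/q$, we get

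$$|Q'(\xi)|_v\le\mu\,2^{O(\Lambda/F)-\Omega(\Lambda/q)}.\tag{6}$$

Together, (5) and (6) give $1/q=O(1/L+1/F)$. But $q=O(L^{s/(s+1)})$. So we can compute a value of $L$ for which this fails whenever $F\ge L$. Fix that value; from now on $L$ and $q$ are constants. Then $Q'(\xi)=0$, and hence $\partial^{\boldsymbol i}Q(\xi)=0$, for all the multi-indices considered.

**Step (vi): the relation.** Apply Theorem 13 with $r=s+1$, $n=N$, $\Delta_j=ND_j$ and $\eta=1/(qN)$. Its hypothesis on the degrees holds for large $F$, because $\Delta_j/\Delta_{j+1}=X_{j+1}/X_j\ge F$.

We obtain an index $j$ and a non-zero integer polynomial $R$ of degree $O(1)$, with $R(\xi_j)=0$ and

$$\Delta_j\log\|R\|=O(\Delta_1+\log\|Q\|)=O(\Lambda/F).$$

Thus $\log\|R\|=O(X_j/F)$. Undoing the change of variables of Step (i) completes the proof. ∎

### A.2 Proof of Lemma 6

Let $(P,\xi,v)$ be the cancellation and let $R$ be its relation. We take $F_0>N$, so that $d\ge1$.

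For each primitive $\boldsymbol k\in\mathbb Z^d$ with $\|\boldsymbol k\|\le2C$, fix a change of variables that makes $\xi^{\boldsymbol k}$ the last coordinate. Let $N'=O(1)$ be such that (C1) holds with $N'$ after any of these changes. Put

$$N_1=\max(2N,N'),\qquad H=6NN'G.$$

**Case 1: $h(\xi^{\boldsymbol k})\le X/H$ for some non-zero $\boldsymbol k$ with $\|\boldsymbol k\|\le2C$.** Dividing $\boldsymbol k$ by the gcd of its entries, we may assume that it is primitive. Change variables so that $\xi_d=\xi^{\boldsymbol k}$, and write $\xi_d=a/b$ in lowest terms. Put

$$P'=(ab)^{N'}P(z_1,\dots,z_{d-1},a/b).$$

Deleting the last coordinate changes the height of a ratio of two monomials by at most $2N'X/H\le X/(2N)$. So distinct terms stay distinct, and (C3) holds with $2N$.

The coefficients of $P'$ are integers. Their logarithms are at most $X/F+2N'X/H$, which is at most $X/G$ when $F\ge2G$.

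In (C4), the left side grows by a factor of at most $2^{2N'X/H}$, and the maximum on the right shrinks by a factor of at most $2^{N'X/H}$. Since $3N'/H\le1/(2N)$, condition (C4) holds with $2N$. We have an $(N_1,G)$-cancellation of dimension $d-1$.

**Case 2: otherwise.** Then the monomials of $R$ satisfy (C3) with $H$ in place of $N$. Also $h(\xi_1)>X/H$, so some place $w$ satisfies

$$\log|\xi_1|_w>\frac{X}{(s+1)H}.$$

Put $\phi(\boldsymbol k)=\log|\xi^{\boldsymbol k}|_w$, which is linear in $\boldsymbol k$. Let $\phi^*$ be its maximum over the exponents of $R$. Let $R'$ consist of the terms of $R$ with $\phi(\boldsymbol k)\ge\phi^*-\tau$, where $\tau=X/(cH)$ and $c$ is a constant.

If the differences of the exponents of $R'$ spanned $\mathbb Q^d$, Cramer's rule would give $\log|\xi_1|_w=O(\tau)$. We choose $c=O(1)$ large enough to exclude this. After division by one of its monomials and a change of variables, $R'$ then involves at most $d-1$ variables.

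Since $R(\xi)=0$, for $F\ge2cCH$ we have

$$|R'(\xi)|_w=|(R-R')(\xi)|_w\le\|R\|\,2^{\phi^*-\tau}\le2^{\phi^*-\tau/2}.$$

The largest monomial of $R'$ has $w$-adic absolute value $2^{\phi^*}$, so (C4) holds with $2cH$. Condition (C2) holds with $F/C$, by the definition of a relation. Thus $R'$ gives an $(N_2,F/C)$-cancellation of dimension $d-1$ at the place $w$, for a computable $N_2=O(H)$. ∎

## B Proof of Proposition 3

We use the following theorem of Waldschmidt and Emsalem [21, Chapter 11]. Let $W$ be a linear subspace of $\mathbb C^k$ with $W\cap\mathbb Q^k=\{0\}$. Then the points of $W$ whose coordinates are logarithms of algebraic numbers form a $\mathbb Q$-vector space of dimension at most $k(k-1)$.

Let $\{p_1,\dots,p_k\}$ be generic. Let $E$ be any finite set of primes that contains it and such that every $p\in E$ satisfies

$$\frac1{\ln p}=\sum_{i=1}^k\frac{r_{p,i}}{\ln p_i}\qquad\text{with all }r_{p,i}\in\mathbb Q.$$

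Put $\boldsymbol z_p=(r_{p,i}\ln p)_{i\le k}$. These vectors are non-zero, and they are linearly independent over $\mathbb Q$ because the numbers $\ln p$ are. Each satisfies $\sum_iz_i/\ln p_i=1$.

Their differences therefore span a $\mathbb Q$-space of dimension $|E|-1$ inside the hyperplane $\sum_iz_i/\ln p_i=0$. By genericity, this hyperplane contains no non-zero rational point. Hence $|E|-1\le k(k-1)$. So $E$ contains at most $(k-1)^2$ primes other than $p_1,\dots,p_k$, which proves the first statement.

Under Schanuel's conjecture, the natural logarithms of multiplicatively independent integers are algebraically independent. Their reciprocals are then linearly independent over $\mathbb Q$. ∎
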